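# Vector bundles that split on a surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a vector bundle on complex projective space. We prove that $E$ is a direct sum of line bundles as soon as its restriction to a single surface is one. No condition is imposed on the surface or on the line bundles. This determines all subschemes on which splitting can be tested. We give versions for other manifolds of Picard number one, with a sharp numerical bound in the case of Grassmannians.

## INTRODUCTION

We work over $\mathbb C$ and say that a vector bundle *splits* if it is a direct sum of line bundles. By a theorem of Horrocks [Ho], a vector bundle on $\mathbb P^n$ splits if it splits on a plane. Which other subvarieties can take the place of the plane? The question is posed for general ambient varieties by Halic [Ha2]. For projective space we answer it completely:

**Theorem 1.** *Let $Y$ be an irreducible projective variety and $f:Y\to\mathbb P^n$ a morphism with $\dim f(Y)\ge2$. If $E$ is a vector bundle on $\mathbb P^n$ and $f^*E$ splits, then $E$ splits. The same holds on a smooth quadric if $\dim f(Y)\ge3$.*

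Here $Y$ may have arbitrary singularities, and the summands of $f^*E$ need not come from the ambient space. Both dimension bounds are optimal (cf. Examples 4.3 and 4.4). In particular, for $n\ge2$ a closed subscheme of $\mathbb P^n$ tests splitting if and only if its dimension is at least two.

More generally, let $X$ be a simply connected projective manifold of dimension $n\ge2$ such that
$$\operatorname{Pic}(X)=\mathbb Z\cdot\mathcal O_X(1)\quad\text{and}\quad H^1(X,\mathcal O_X(t))=0\ \text{ for all } t,\tag{$*$}$$
with $\mathcal O_X(1)$ ample. Fano manifolds with $b_2=1$ and complete intersections of dimension at least three are of this kind. Put $H=c_1(\mathcal O_X(1))$. Given $f:Y\to X$, we say that $E$ *splits numerically on $Y$* if $f^*E$ has a filtration by subbundles whose quotients are line bundles with first Chern classes in $\mathbb Q\cdot f^*H\subset H^2(Y,\mathbb Q)$.

**Theorem 2.** *Let $X$ be as above and let $f:Y\to X$ be a morphism from an irreducible projective variety. Assume that*

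(A) *$X$ is homogeneous, or $f$ is the inclusion of a local complete intersection with nef normal bundle;*

(B) *$\gamma\cdot H^{n-2}=0$ for every $\gamma\in H^4(X,\mathbb Q)$ with $f^*\gamma=0$.*

*Then every vector bundle on $X$ which splits numerically on $Y$ splits.*

Condition (B) holds if $f^*$ is injective on $H^4(X,\mathbb Q)$, hence for every surface if $b_4(X)=1$. On a Grassmannian it prescribes the class of a surface up to a multiple, and this can be relaxed:

**Theorem 3.** *Let $X$ be a Grassmannian whose universal subbundle $S$ and quotient bundle $Q$ have ranks $k,l\ge2$. Let $f:Y\to X$ be a morphism from an irreducible projective surface, generically finite onto its image, such that*
$$-\frac1k<\frac{c_2(f^*S)-c_2(f^*Q)}{(f^*H)^2}<\frac1l .$$
*Then every vector bundle on $X$ which splits numerically on $Y$ splits.*

The interval cannot be enlarged at either end (cf. Example 5.4).

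The earlier extensions of Horrocks' criterion known to me rest on cohomology vanishing and need special subvarieties. Bakhtary [Ba] treats ample divisors in manifolds on which $H^1$ and $H^2$ of all line bundles vanish, and Česnavičius [Če] treats complete intersections. Halic tests splitting on thickenings of ample subvarieties [Ha1], and on very general deformations of $q$-ample subvarieties [Ha2]. He also shows that on a Grassmannian it can be tested on $Gr(2,4)$. No thickening or deformation is needed here (cf. Corollary 4.1). On the other hand, our method does not reach ambient varieties of higher Picard number, which [Ba], [Ha1] and [Ha2] allow.

The argument has three steps, and never lifts the splitting to a neighbourhood of $Y$. First, the Atiyah class shows that the summands in Theorem 1 have classes proportional to $f^*H$. This uses an observation from [EGPS]. Next, these classes bound the Harder–Narasimhan polygon of $E$ from above. Finally, they also compute $ch_2(E)$, and the two facts together force equality in Bogomolov's inequality for every stable factor of $E$. The last step is modelled on Simpson's treatment of semistable sheaves with vanishing Chern classes [Si]. For Theorem 3 we sharpen Bogomolov's inequality on Grassmannians.

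## 1.

We begin with the first Chern classes of direct summands.

**(1.1) Lemma.** *Let $f:Y\to X$ be a morphism of projective manifolds, $E$ a vector bundle on $X$, and $F$ a direct summand of $f^*E$. Then $c_1(F)\in H^1(Y,\Omega^1_Y)$ lies in the image of*
$$df:H^1(Y,f^*\Omega^1_X)\longrightarrow H^1(Y,\Omega^1_Y).$$

*Proof.* Let $at(E)\in H^1(X,\mathcal End(E)\otimes\Omega^1_X)$ be the Atiyah class [At]. It is compatible with pull-backs and direct sums, and its trace is the first Chern class up to a universal nonzero constant. Let $p\in\operatorname{End}(f^*E)$ be the projector onto $F$. Then
$$\operatorname{tr}\bigl(p\circ f^*at(E)\bigr)\in H^1(Y,f^*\Omega^1_X)$$
is mapped by $df$ to $\operatorname{tr}(p\circ at(f^*E))=\operatorname{tr}(at(F))$. ∎

**(1.2) Lemma.** *In the situation of (1.1), let $Y$ be connected and $f$ generically finite onto its image. Suppose that $X=\mathbb P^n$ and $\dim Y\ge2$, or that $X$ is a smooth quadric and $\dim Y\ge3$. Then $c_1(F)\in\mathbb Q\cdot f^*H$.*

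*Proof.* The line bundle $f^*\mathcal O(1)$ is nef and big. By Kawamata–Viehweg vanishing,
$$H^i(Y,f^*\mathcal O(-t))=0\quad\text{for } t>0,\ i<\dim Y.\tag{1.3}$$
For $X=\mathbb P^n$ consider, as in [EGPS], the Euler sequence
$$0\longrightarrow f^*\Omega^1_{\mathbb P^n}\longrightarrow f^*\mathcal O(-1)^{n+1}\longrightarrow\mathcal O_Y\longrightarrow0 .$$
By (1.3), the group $H^1(Y,f^*\Omega^1_{\mathbb P^n})$ is spanned by the pull-back of the hyperplane class. For a quadric $X\subset\mathbb P^{n+1}$ we have in addition
$$0\longrightarrow f^*\mathcal O(-2)\longrightarrow f^*\Omega^1_{\mathbb P^{n+1}}\longrightarrow f^*\Omega^1_X\longrightarrow0 .$$
Since $H^2(Y,f^*\mathcal O(-2))=0$, the hyperplane class spans $H^1(Y,f^*\Omega^1_X)$ here too.

In both cases (1.1) gives $c_1(F)=a\cdot f^*H$ with $a\in\mathbb C$. Both classes are rational and $f^*H\ne0$, so $a\in\mathbb Q$. ∎

## 2.

In this section and the next, $X$ is a simply connected projective manifold of dimension $n\geq 2$ satisfying $(*)$. We fix a nonconstant morphism $f:Y\to X$ from an irreducible projective variety which satisfies (A). We also fix a bundle $E$ of rank $r$ on $X$ which splits numerically on $Y$. Number the quotients $L_1,\dots,L_r$ of the filtration of $f^*E$, regardless of their position in it, so that
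$$c_1(L_i)=a_i\cdot f^*H,\qquad a_1\ge\dots\ge a_r.\tag{2.1}$$
Then $c_1(E)=(a_1+\dots+a_r)H$.

**(2.2) Lemma.** *If $F\subset E$ is a subsheaf of rank $s\geq 1$ with $c_1(F)=bH$, then $b\le a_1+\dots+a_s$.*

*Proof.* The map $\bigwedge^sF\to\bigwedge^sE$ factors through $(\bigwedge^sF)^{**}=\mathcal O_X(b)$. It therefore defines a nonzero section $\sigma$ of $V=(\bigwedge^sE)(-b)$. We claim that there are a nef vector bundle $M$ on $Y$ and a nonzero map $M\to f^*V$.

Suppose first that a connected algebraic group $G$ acts transitively on $X$. For general $g\in G$, the translate $gf(Y)$ is not contained in the zero locus of $\sigma$. Hence $H^0(Y,(gf)^*V)\ne0$ for general $g$. By semicontinuity this holds for all $g$, in particular for $g=1$. So we can take $M=\mathcal O_Y$.

Suppose next that $Y\subset X$ is a local complete intersection with ideal sheaf $\mathcal I$ and nef normal bundle $N$. By Krull's intersection theorem there is a largest $m\ge0$ such that $\sigma$ is a section of $\mathcal I^mV$. Its image in $\mathcal I^mV/\mathcal I^{m+1}V=S^mN^*\otimes V|_Y$ is nonzero. So we can take $M=S^mN$.

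Now $f^*V$ is filtered by the line bundles
$$L_I(-b)=f^*\mathcal O_X(-b)\otimes\bigotimes_{i\in I}L_i,\qquad |I|=s,$$
so $M$ has a nonzero map to one of them. Pull this map back to the normalization of a curve in $Y$ which is not contracted by $f$ and on which the map does not vanish identically. As $M$ is nef, $L_I(-b)$ has nonnegative degree on this curve. Thus $b\le\sum_{i\in I}a_i\le a_1+\dots+a_s$. ∎

## 3.

Stability will mean slope stability with respect to $H$. For a torsion free sheaf $F$ of rank $\rho>0$, write $c_1(F)=\rho\,\mu(F)H$ and
$$\Delta(F)=c_1(F)^2-2\rho\,ch_2(F)=2\rho\,c_2(F)-(\rho-1)c_1(F)^2 .$$
We use Bogomolov's inequality, with its equality case, in the form due to Bando and Siu ([BS], Corollary 3):

**Theorem.** *A stable reflexive sheaf $F$ satisfies $\Delta(F)\cdot H^{n-2}\ge0$. If equality holds, then $F$ is locally free and projectively flat.*

On the simply connected manifold $X$, a projectively flat bundle is a sum of copies of one line bundle. Hence
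$$\Delta(F)\cdot H^{n-2}>0\quad\text{for every stable reflexive } F \text{ of rank}>1.\tag{3.1}$$
If $F$ is only torsion free, then
$$\Delta(F)=\Delta(F^{**})+2\rho\,[Z_F],\tag{3.2}$$
where $Z_F$ is the effective cycle of codimension two defined by $F^{**}/F$.

Call a class $\eta\in H_4(X,\mathbb R)$ *positive* if

(a) $[Z]\cdot\eta>0$ for every subvariety $Z$ of codimension two, and

(b) $\Delta(F)\cdot\eta>0$ for every stable reflexive sheaf $F$ of rank greater than one.

Note that (a) implies $H^2\cdot\eta>0$. By (3.1) the class $H^{n-2}$ is positive.

**(3.3) Proposition.** *For every positive class $\eta$ we have*
$$2\,ch_2(E)\cdot\eta\le\Bigl(\sum_i a_i^2\Bigr)H^2\cdot\eta .$$
*If equality holds, then the $a_i$ are integers and $E\simeq\bigoplus_i\mathcal O_X(a_i)$.*

Here $Y$ may be a curve. For a line in $\mathbb P^n$ the statement goes back to Elencwajg and Forster [EF].

*Proof.* Refine the Harder–Narasimhan filtration of $E$ to a filtration
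$$0=E_0\subset E_1\subset\dots\subset E_m=E$$
whose quotients $F_j=E_j/E_{j-1}$ are torsion free and stable, of ranks $\rho_j$. Let $b_1\ge\dots\ge b_r$ be the list of the slopes $\mu(F_j)$, each repeated $\rho_j$ times. Put
$$A_s=a_1+\dots+a_s,\qquad B_s=b_1+\dots+b_s .$$
Then $A_0=B_0$ and $A_r=B_r$. By (2.2) we have $B_s\le A_s$ whenever $s$ is the rank of some $E_j$. Between two consecutive such ranks $B_s$ is linear and $A_s$ is concave in $s$. So $B_s\le A_s$ for all $s$. Summation by parts gives
$$\sum_i a_i^2-\sum_i b_i^2=\sum_i(a_i-b_i)^2+2\sum_{s=1}^{r-1}(b_s-b_{s+1})(A_s-B_s)\ \ge\ 0,\tag{3.4}$$
with equality only if $a_i=b_i$ for all $i$.

By additivity of the Chern character and (3.2),
$$\Bigl(\sum_i a_i^2\Bigr)H^2-2\,ch_2(E)=\Bigl(\sum_i a_i^2-\sum_i b_i^2\Bigr)H^2+\sum_j\Bigl(\frac{\Delta(F_j^{**})}{\rho_j}+2[Z_{F_j}]\Bigr).\tag{3.5}$$
The sheaves $F_j^{**}$ are stable, and those of rank one are line bundles, with $\Delta=0$. So every term on the right is nonnegative on $\eta$, which proves the inequality.

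In case of equality all these terms vanish on $\eta$. Then (3.4) gives $a_i=b_i$, condition (b) gives $\rho_j=1$, and condition (a) gives $Z_{F_j}=0$. Thus $F_j^{**}=\mathcal O_X(a_j)$, and $F_j=F_j^{**}$ for all $j$ outside a closed set $Z$ of codimension at least three. The local cohomology groups $H^1_Z$ and $H^2_Z$ of a line bundle vanish, so
$$H^1(X\setminus Z,\mathcal O_X(t))=H^1(X,\mathcal O_X(t))=0\quad\text{for all } t.$$
Hence the filtration splits over $X\setminus Z$. The resulting isomorphism $E\simeq\bigoplus_j\mathcal O_X(a_j)$ and its inverse extend across $Z$ by Hartogs' theorem. ∎

## 4.

We can now prove Theorem 2. By (B) we have $f^*H^2\neq0$, so $f$ is not constant. With the notation of (2.1), the class
$$\gamma=2\,ch_2(E)-\Bigl(\sum_i a_i^2\Bigr)H^2$$
satisfies $f^*\gamma=0$. Hence $\gamma\cdot H^{n-2}=0$ by (B). This is the equality case of (3.3) for $\eta=H^{n-2}$, and so $E$ splits.

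For Theorem 1, choose an irreducible subvariety of $Y$ on which $f$ is generically finite. Take it of dimension two in the case of $\mathbb P^n$, and of dimension three in the case of a quadric. Replace $Y$ by a resolution of this subvariety. Then $f^*E$ still splits, and by (1.2) the bundle $E$ splits numerically on $Y$.

Condition (A) holds because $X$ is homogeneous. Unless $X$ is the four-dimensional quadric, $H^4(X,\mathbb Q)$ is spanned by $H^2$, and (B) follows from $f^*H^2\ne0$. On the four-dimensional quadric $f_*[Y]=dH$ with $d>0$, and (B) follows from
$$d\,\gamma\cdot H^2=f^*\gamma\cdot f^*H .$$
So Theorem 2 applies, and Theorem 1 is proved.

**(4.1) Corollary.** *Let $X$ be as in Theorem 2. Let $Y\subset X$ be a smooth subvariety of dimension at least four which is ample in the sense of [Ott]. Then a vector bundle on $X$ splits if and only if it splits on $Y$.*

*Proof.* By [Ott] the normal bundle of $Y$ is ample. Moreover, $H^i(X,\mathbb Q)\to H^i(Y,\mathbb Q)$ is bijective for $i<\dim Y$ and injective for $i=\dim Y$. This gives (A) and (B). The first Chern class of any line bundle on $Y$ comes from a rational $(1,1)$-class on $X$, hence is a multiple of $H|_Y$. Now apply Theorem 2. ∎

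**(4.2) Corollary.** *Let $Z\subset\mathbb P^n$, $n\ge4$, be a local complete intersection of pure codimension two with $\omega_Z\simeq\mathcal O_Z(e)$ for some $e$. If the normal bundle of $Z$ splits on some surface contained in $Z$, then $Z$ is a complete intersection.*

*Proof.* By Serre's construction, $Z$ is the zero scheme of a section of a rank two bundle $E$ on $\mathbb P^n$, and $E|_Z$ is the normal bundle. By Theorem 1 the bundle $E$ splits. ∎

For smooth $Z$ and $n\ge6$ the condition on $\omega_Z$ is automatic, by the Barth–Larsen theorem. Decomposable normal bundles on the whole of a smooth $Z$ were studied by Hulek and Van de Ven [HV] and by Basili and Peskine [BP].

The next two examples show that the dimension bounds of Theorem 1 cannot be lowered.

**(4.3) Example.** Let $C\subset\mathbb P^n$, $n\ge2$, be any closed subscheme of dimension at most one. For large $d$ choose forms $g_1,g_2$ of degree $d$ without common zero on $C$, and forms $g_3,\dots,g_m$ generating the sheaf $\mathcal I_C(d)$. Together they define a vector bundle $E$ by
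$$0\longrightarrow E\longrightarrow\mathcal O^m\longrightarrow\mathcal O(d)\longrightarrow0 .$$
Then $E|_C\simeq\mathcal O_C^{m-2}\oplus\mathcal O_C(-d)$. But $H^1(\mathbb P^n,E(-d))\ne0$, so $E$ does not split.

**(4.4) Example.** A spinor bundle on a smooth quadric of dimension at least three is stable of rank at least two. Its restriction to a smooth linear section $\mathbb P^1\times\mathbb P^1$ is a sum of copies of $\mathcal O(-1,0)$ and $\mathcal O(0,-1)$ (cf. [Ota]). This also shows that the condition on first Chern classes in Theorems 2 and 3 cannot be dropped.

## 5.

Let $X$ be the Grassmannian of Theorem 3, parametrizing subspaces $\Lambda$ of dimension $k$ in $\mathbb C^{k+l}$. What we need is a larger supply of positive classes.

**(5.1) Proposition.** *A class $\eta\in H_4(X,\mathbb R)$ with $\Delta(S)\cdot\eta>0$ and $\Delta(Q)\cdot\eta>0$ is positive.*

We follow the usual curvature proof of Bogomolov's inequality, with the power of the Kähler form replaced by another closed form, as is done for instance in [CW].

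*Proof.* The group $H_4(X,\mathbb R)$ has a basis given by the planes
$$\Pi_1=\{\mathbb C^{k-1}\subset\Lambda\subset\mathbb C^{k+2}\},\qquad\Pi_2=\{\mathbb C^{k-2}\subset\Lambda\subset\mathbb C^{k+1}\}.$$
The dual basis consists of the Schubert classes $c_2(Q)$ and $c_2(S)$, whose sum is $H^2$. If $\eta=m_1\Pi_1+m_2\Pi_2$, then
$$\Delta(S)\cdot\eta=(k+1)m_2-(k-1)m_1,\qquad\Delta(Q)\cdot\eta=(l+1)m_1-(l-1)m_2.\tag{5.2}$$
The hypothesis gives
$$(k+1)(l+1)m_2>(k-1)(l+1)m_1>(k-1)(l-1)m_2 .$$
So $m_2>0$, and then $m_1>0$. The class of a subvariety is a nonzero combination of Schubert classes with nonnegative coefficients, so (a) holds.

For (b), fix a Kähler form $\omega$ in the class $H$ which is invariant under $U(k+l)$. Since $X$ is a symmetric space, all invariant forms are closed, and $\eta$ is Poincaré dual to an invariant form $\Omega$. We first prove a pointwise statement:

**(5.3)** *If $\alpha\ne0$ is a real $(1,1)$-form at a point of $X$ with $\operatorname{tr}_\omega\alpha=0$, then $-\alpha\wedge\alpha\wedge\Omega$ is a positive multiple of the volume form.*

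The tangent space at the point is $T=U\otimes W$, where $U$ and $W$ are the fibres of $S^*$ and $Q$. Under $U(k)\times U(l)$ we have the decomposition
$$\textstyle\bigwedge^2T=(S^2U\otimes\bigwedge^2W)\oplus(\bigwedge^2U\otimes S^2W)$$
into two non-isomorphic irreducible modules, of dimensions
$$d_1=\tfrac14kl(k+1)(l-1),\qquad d_2=\tfrac14kl(k-1)(l+1).$$
Let $\tau_U$ and $\tau_W$ be the involutions of $T\otimes T$ which exchange the two factors $U$ and the two factors $W$, respectively. The projectors onto the two modules are
$$P_1=\tfrac14(1+\tau_U)(1-\tau_W),\qquad P_2=\tfrac14(1-\tau_U)(1+\tau_W).$$

Identify real $(p,p)$-forms with Hermitian endomorphisms of $\bigwedge^pT$ in the standard way, so that $\omega^p/p!$ becomes the identity. If $\alpha$ corresponds to $A$, then $\alpha\wedge\alpha$ corresponds to $2\bigwedge^2A$. By Schur's lemma there are constants $\theta_1,\theta_2$ such that
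$$B\wedge\Omega=\bigl(\theta_1\operatorname{tr}(BP_1)+\theta_2\operatorname{tr}(BP_2)\bigr)\,\mathrm{vol}$$
for every real $(2,2)$-form $B$.

To determine them, let $\varphi_i$ be the invariant form given by $P_i$. It restricts to $\omega^2/2$ on $\Pi_i$ and to zero on the other plane. Both planes have degree one. Computing $\int_X\varphi_i\wedge\Omega$ in two ways gives
$$\theta_i\,d_i\,\mathrm{vol}(X)=m_i/2 .$$

Now let $\operatorname{tr}A=0$. Using partial traces, put
$$x=\operatorname{tr}\bigl((\operatorname{tr}_WA)^2\bigr),\qquad y=\operatorname{tr}\bigl((\operatorname{tr}_UA)^2\bigr),\qquad z=\operatorname{tr}(A^2),\qquad w=x-y .$$
The numbers $x,y,z$ are the traces of $A\otimes A$ composed with $\tau_U$, $\tau_W$ and $\tau_U\tau_W$. Hence
$$-4\operatorname{tr}\bigl((A\otimes A)P_1\bigr)=z-w,\qquad-4\operatorname{tr}\bigl((A\otimes A)P_2\bigr)=z+w .$$
So $-\alpha\wedge\alpha\wedge\Omega/\mathrm{vol}$ is a positive constant times
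$$\Phi=\frac{m_1(z-w)}{(k+1)(l-1)}+\frac{m_2(z+w)}{(k-1)(l+1)} .$$
The Cauchy–Schwarz inequality gives $0\le x\le lz$ and $0\le y\le kz$. Thus $-kz\le w\le lz$. The expression $\Phi$ is affine in $w$, and by (5.2) its values at $w=-kz$ and $w=lz$ are
$$\frac{\Delta(Q)\cdot\eta}{l^2-1}\,z\qquad\text{and}\qquad\frac{\Delta(S)\cdot\eta}{k^2-1}\,z .$$
Both are positive when $A\ne0$. This proves (5.3).

Let now $F$ be a stable reflexive sheaf. By [BS], Theorem 3, it carries a Hermitian–Einstein metric on its locally free locus which is *admissible*: the curvature is square integrable and its $\omega$-trace is bounded. The induced metric on the reflexive sheaf $\mathcal End(F)$ is admissible too, and its curvature $R$ satisfies $\operatorname{tr}_\omega R=0$.

For an admissible metric on a reflexive sheaf, the second Chern character form defines a closed current representing $ch_2$ (cf. [SW]). Since $F$ is locally free in codimension two, we have $ch_2(\mathcal End(F))=-\Delta(F)$. Therefore
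$$\Delta(F)\cdot\eta=-\frac1{8\pi^2}\int_X\operatorname{tr}(iR\wedge iR)\wedge\Omega .$$
At a point write $iR=\sum_\nu\alpha_\nu\otimes M_\nu$, where the $M_\nu$ form an orthonormal basis of the Hermitian endomorphisms of the fibre. The $\alpha_\nu$ are real $(1,1)$-forms of trace zero, and
$$\operatorname{tr}(iR\wedge iR)=\sum_\nu\alpha_\nu\wedge\alpha_\nu .$$
By (5.3) we get $\Delta(F)\cdot\eta>0$ unless $R=0$. If $R=0$, then $\Delta(F)=0$, and $F$ has rank one by (3.1). This proves (b). ∎

To deduce Theorem 3, take $\eta=f_*[Y]$. Then $m_1=c_2(f^*Q)$, $m_2=c_2(f^*S)$ and $m_1+m_2=(f^*H)^2>0$. By (5.2), the two inequalities of the theorem say that $\Delta(S)\cdot\eta>0$ and $\Delta(Q)\cdot\eta>0$. So $\eta$ is positive. If $E$ splits numerically on $Y$, then
$$2\,ch_2(E)\cdot\eta=\Bigl(\sum_i a_i^2\Bigr)H^2\cdot\eta ,$$
and $E$ splits by (3.3). This finishes the proof of Theorem 3.

**(5.4) Example.** Let $e_1,\dots,e_k$ be nonnegative integers, not all zero. The bundle $\bigoplus_i\mathcal O(e_i)$ on $\mathbb P^2$ is generated by $k+2\le k+l$ general sections. It is therefore of the form $f^*S^*$ for a finite morphism $f:\mathbb P^2\to X$. So $S$ splits numerically on $\mathbb P^2$. It does not split on $X$, because $c_2(S)$ is not a multiple of $H^2$. Here
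$$\frac{c_2(f^*S)-c_2(f^*Q)}{(f^*H)^2}=-\frac{\sum_i e_i^2}{(\sum_i e_i)^2} .$$
These values include $-1/k$ and are dense in $[-1,-1/k]$. The same construction for $Q$ gives $1/l$ and a dense subset of $[1/l,1]$. The ratio lies in $[-1,1]$ for every surface, since $m_1,m_2\ge0$. Hence the interval of Theorem 3 is the largest open subset of $[-1,1]$ for which the statement holds.

## 6.

We close with two questions which the above arguments leave open.

**(6.1) Question.** Does Theorem 1 hold in positive characteristic?

The first obstacle is Lemma 1.1, which then sees Chern classes only modulo $p$.

**(6.2) Question.** Which subvarieties test splitting on a product of projective spaces of dimensions at least two?

Here the classes of the summands need not be proportional to one polarization. By the Hodge index theorem their squares can then be too small to force equality in Bogomolov's inequality.
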